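\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bF}{\mathbb F}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sd}{\mathbin{\triangle}}

\title[Almost all access structures]{Almost all access structures have bounded information ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \emph{information ratio} of an access structure is the factor by which the shares must be longer than the secret in a secret sharing scheme for it. We show that almost all access structures on $[n]$ have information ratio bounded by an absolute constant; it follows that a typical access structure is far from being the hardest. The same method gives a linear representation of a weighted average of any sparse paving matroid with a uniform matroid.
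\end{abstract}

\maketitle

\section{Introduction}

An \emph{access structure} on $E = [n]$ is a nonempty family $\Gamma$ of nonempty subsets of $E$ that is closed under taking supersets. A \emph{secret sharing scheme} for $\Gamma$ consists of jointly distributed finite random variables $\xi,\xi_1,\dotsc,\xi_n$, where the \emph{secret} $\xi$ is uniform and nonconstant, and the \emph{shares} $\xi_e$ satisfy
\[
H(\xi \mid \xi_e \colon e \in X) =
\begin{cases} 0 & \text{if } X \in \Gamma,\\ H(\xi) & \text{if } X \notin \Gamma. \end{cases}
\]
The \emph{information ratio} $\sigma(\Gamma)$ is the infimum of $\max_e H(\xi_e)/H(\xi)$ over all such schemes; it is always at least $1$.

Csirmaz~\cite{Csirmaz} found access structures with $\sigma(\Gamma) = \Omega(n/\log n)$, while the general upper bounds, such as that of~\cite{ApplebaumNir}, are exponential in $n$. For many measures of complexity a random object is about as hard as any other. With this in mind, Beimel and Farr\`as~\cite{BeimelFarras} took up the problem of how large the shares must be for \emph{almost all} access structures. They proved an upper bound of $2^{\tilde O(\sqrt n)}$, and we know of no better bound for secrets of any length. Our main theorem determines the typical information ratio up to a constant factor.

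\begin{theorem}\label{main}
The proportion of access structures $\Gamma$ on $[n]$ with $\sigma(\Gamma) \le 40000$ tends to $1$ as $n \to \infty$.
\end{theorem}

In particular, Csirmaz's examples are harder than almost all access structures by a factor of $\Omega(n/\log n)$. Our schemes are linear, and their secrets have length doubly exponential in $n$. We therefore do not improve the bound of~\cite{BeimelFarras} for one-bit secrets, to which it also applies.

An access structure is an \emph{$r$-slice} if it contains every set of size more than $r$ and no set of size less than $r$. Applebaum and Arkis~\cite{ApplebaumArkis} proved that the information ratio of an $r$-slice is bounded by a function of $r$, and their exponential function was lowered to $O(r^2)$ in~\cite{ABFNP}. On the way to Theorem~\ref{main}, we remove the dependence on $r$ altogether.

\begin{theorem}\label{slices}
For all $n$ and $r$, every $r$-slice on $[n]$ has information ratio at most $4$.
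\end{theorem}

We use the matroid terminology of~\cite{Oxley}. The \emph{Johnson graph} $J(n,r)$ has vertex set $\binom{E}{r}$, with two sets adjacent if they share $r-1$ elements; its stable sets are the sets of nonbases of the rank-$r$ sparse paving matroids on $E$. We write $X \sd Y$ for symmetric difference, and call $|X \sd Y|$ the \emph{distance} between $X$ and $Y$. A \emph{ball} is the family of all sets within a given distance of a given set. Logarithms have base two.

Our method is related to the work of Nelson and van der Pol~\cite{NelsonPol}. They exploited the fact that the nonbases of a sparse paving matroid can be chosen almost independently of one another to find doubly exponentially many matroids satisfying Ingleton's inequality, and they showed that the matroids arising from the sum colouring of Graham and Sloane~\cite{GrahamSloane} also satisfy it. There are too few representable matroids~\cite{Nelson} for such a large family to be representable. However, we show that the nonbases can be chosen with complete freedom, even in a linear representation, if each one is only required to lose a quarter of a unit of rank.

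\begin{theorem}\label{quarter}
Let $1 \le r \le n$ and $\mathcal H \subseteq \binom{E}{r}$. There are an integer $d > 0$ and subspaces $W_1,\dotsc,W_n$ of a vector space over a finite field such that, for all $X \subseteq E$,
\[
\frac{1}{d}\dim \sum_{e \in X} W_e =
\begin{cases} r - \tfrac14 & \text{if } X \in \mathcal H,\\ \min(|X|,r) & \text{otherwise.} \end{cases}
\]
\end{theorem}

Thus, if $M$ is any rank-$r$ sparse paving matroid on $E$, then $\tfrac14 r_M + \tfrac34 r_{U_{r,n}}$ satisfies every linear rank inequality that is valid over finite fields.

To prove Theorem~\ref{quarter}, we represent the Graham--Sloane matroids by polynomials, as in Shamir's threshold scheme~\cite{Shamir}, and then replace the evaluation points by commuting operators, so that every set receives its own colour. The operators act on a space whose basis is indexed by all Boolean functions. This indexing, and the device of pairing a function with its translate by a fixed function, are due to Applebaum and Arkis~\cite{ApplebaumArkis}. To pass from one layer of $2^E$ to the three layers that a typical access structure occupies, we use one further fact: a ball of linear radius is only a constant factor larger than the concentric ball whose radius is smaller by two.

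\section{Representing a quarter of a nonbasis}\label{representing}

In what follows, $\bF$ is a finite field of characteristic $2$, and $\alpha_1,\dotsc,\alpha_n$ are distinct nonzero elements of $\bF$. Let $V$ be a finite-dimensional vector space over $\bF$, and let $T_1,\dotsc,T_n$ be commuting linear maps on $V$ whose squares are the identity. Write $a_e = \alpha_eT_e$, and for $X \subseteq E$ write $\alpha_X = \prod_{e \in X}\alpha_e$ and $T_X = \prod_{e \in X}T_e$. If $e \ne f$, then $(a_e - a_f)^2$ is the nonzero scalar $\alpha_e^2 + \alpha_f^2$, so $a_e - a_f$ is invertible.

A sequence $V_0,V_1,\dotsc$ of subspaces of $V$ is \emph{admissible} if $T_eV_\ell \subseteq V_{\ell+1}$ for all $e$ and $\ell$. Given such a sequence and an integer $k \ge 0$, let $\cP_k$ be the space of polynomials
\[
P(t) = c_0t^k + c_1t^{k-1} + \dotsb + c_k \qquad\text{with } c_\ell \in V_\ell \text{ for each } \ell,
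\]
and let $\cP_k = \{0\}$ for $k < 0$. We evaluate such a polynomial at $a_e$ by setting $P(a_e) = \sum_\ell a_e^{k-\ell}c_\ell \in V$.

\begin{lemma}\label{division}
Let $P \in \cP_k$ and $X \subseteq E$. Then $P(a_e) = 0$ for all $e \in X$ if and only if $P = \prod_{e \in X}(t-a_e)\, g$ for some $g \in \cP_{k-|X|}$. The map $g \mapsto \prod_{e \in X}(t-a_e)\,g$ is a linear injection from $\cP_{k-|X|}$ to $\cP_k$, and the image of $g$ has constant term $\alpha_XT_X\,g(0)$.
\end{lemma}
\begin{proof}
By admissibility, multiplication by $t-a_e$ maps $\cP_{j-1}$ into $\cP_j$ for every $j$, and it is injective because $t-a_e$ is monic. This gives the last sentence of the lemma. As the $a_e$ commute, the polynomial $(t-a_e)g$ takes the value $(a_f-a_e)g(a_f)$ at $a_f$, which gives the `if' direction.

For the converse, we may assume that $k \ge 0$ and that there is some $e \in X$. Define $g_0 = c_0$ and $g_\ell = c_\ell + a_eg_{\ell-1}$ for $1 \le \ell \le k$. Then $g_\ell \in V_\ell$ for each $\ell$, and $g_k = P(a_e) = 0$. Hence $g = \sum_{\ell<k}g_\ell t^{k-1-\ell}$ belongs to $\cP_{k-1}$ and satisfies $P = (t-a_e)g$. For each $f \in X-\{e\}$, the invertibility of $a_f-a_e$ gives $g(a_f) = 0$, and the result follows by induction on $|X|$.
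\end{proof}

Suppose for a moment that $V = V_0 = V_1 = \dotsb = \bF$, and that each $T_e$ is the identity. By Lemma~\ref{division}, the evaluation maps on the space $\{P \in \cP_r \colon c_r = \gamma c_0\}$ represent a matroid whose nonbases are the $r$-sets $X$ with $\alpha_X = \gamma$. If $\alpha_e = \zeta^e$ for an element $\zeta$ of order $n$, and $\gamma$ is a power of $\zeta$, then these sets form a class of the Graham--Sloane colouring $X \mapsto \sum_{e \in X} e \bmod n$. We now choose the $T_e$ so that the `colour' $T_X$ determines $X$.

For an integer $q \ge 2$, let $\Omega_q$ be the set of all functions from $2^E$ to $\bZ_q$, and let $V(q)$ be the vector space over $\bF$ with basis $(b_\omega \colon \omega \in \Omega_q)$. For $\Lambda \subseteq \Omega_q$, let $\langle\Lambda\rangle$ denote the span of $\{b_\omega \colon \omega \in \Lambda\}$. Define
\begin{equation}\label{shift}
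T_eb_\omega = b_{\omega'}, \qquad\text{where } \omega'(Z) = \omega(Z \sd \{e\}) \text{ for all } Z \subseteq E.
\end{equation}
These maps commute, and their squares are the identity. The map $T_X$ acts in the same way, with $X$ in place of $\{e\}$.

\begin{proof}[Proof of Theorem~\ref{quarter}]
Let $V = V(2)$ and $d = \dim V$. Set $V_0 = \langle\{\omega \colon \omega(\varnothing) = 0\}\rangle$ and $V_\ell = V$ for $\ell \ge 1$. This sequence is admissible, and $T_XV_0 = \langle\{\omega \colon \omega(X) = 0\}\rangle$ for each $X$.

Let $\chi \in \Omega_2$ be the indicator function of $2^E-\mathcal H$, which is nonzero. The pairs $\{\omega,\omega+\chi\}$ partition $\Omega_2$. Let $U$ be the span of the vectors $b_\omega + b_{\omega+\chi}$, so that $\dim U = \dim V_0 = d/2$. The dimension of $U \cap T_XV_0$ is the number of pairs in which both functions vanish at $X$. This number is $d/4$ if $X \in \mathcal H$, and is zero otherwise.

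Let $\cC = \{P \in \cP_r \colon P(0) \in U\}$, which has dimension $rd$. Let $W_e$ be the subspace of the dual of $\cC$ spanned by the $d$ coordinates of the map $P \mapsto P(a_e)$. Then $\sum_{e \in X}W_e$ has dimension $rd - \dim K_X$, where $K_X$ is the space of all $P \in \cC$ that vanish at $a_e$ for each $e \in X$. By Lemma~\ref{division},
\[
K_X \cong \{g \in \cP_{r-|X|} \colon T_X\,g(0) \in U\}.
\]
If $|X| > r$, then this space is zero, and if $|X| = r$, then it is isomorphic to $U \cap T_XV_0$. If $|X| < r$, then the leading and constant coefficients of $g$ each range over a space of dimension $d/2$ and the others are unrestricted, so $\dim K_X = (r-|X|)d$. In each case we obtain the stated dimension.
\end{proof}

\section{Linear schemes}

A \emph{linear scheme} is a subspace $\cC$ of $\bF_2^{s} \oplus \bF_2^{d_1} \oplus \dotsb \oplus \bF_2^{d_n}$, where $s \ge 1$; its \emph{ratio} is $\max_e d_e/s$. (Such schemes are often called \emph{multi-linear}.) We call the first component of a vector its secret, and the others its shares. For $X \subseteq E$, let $I(X)$ be the space of secrets of those vectors in $\cC$ whose shares indexed by $X$ are all zero. We say that $X$ is \emph{qualified} if $I(X) = \{0\}$, and \emph{blind} if $I(X) = \bF_2^s$. Subsets of blind sets are blind. The same definitions make sense over $\bF$, and restricting scalars to $\bF_2$ preserves the ratio, the qualified sets and the blind sets.

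For $\cA,\cN \subseteq 2^E$, let $\lambda(\cA,\cN)$ be the infimum of the ratios of the linear schemes in which every set in $\cA$ is qualified and every set in $\cN$ is blind. If a vector is chosen uniformly at random from $\cC$, then, given its shares indexed by $X$, its secret is uniform on a coset of $I(X)$. Therefore $\sigma(\Gamma) \le \lambda(\Gamma,2^E-\Gamma)$ for every access structure $\Gamma$.

The following facts are standard; for duality, see~\cite{JacksonMartin}. We write $\overline{\cA}$ for $\{E-X \colon X \in \cA\}$.

\begin{lemma}\label{operations}
For all families $\cA,\cA',\cN,\cN'$ of subsets of $E$,
\begin{enumerate}[(i)]
\item $\lambda(\cA,\cN) = \lambda(\overline{\cN},\overline{\cA})$,
\item $\lambda(\cA \cup \cA',\cN) \le \lambda(\cA,\cN) + \lambda(\cA',\cN)$, and
\item $\lambda(\cA,\cN \cup \cN') \le \lambda(\cA,\cN) + \lambda(\cA,\cN')$.
\end{enumerate}
\end{lemma}
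\begin{proof}
A linear functional of the secret agrees on $\cC$ with a linear functional of the shares indexed by $X$ if and only if it vanishes on $I(X)$. Hence the space $I(E-X)$ for the scheme $\cC^\perp$ is the orthogonal complement of the space $I(X)$ for $\cC$, which gives (i).

For (ii), take two schemes, and replace each by a direct sum of copies of itself so that their secrets have the same length. Form a new scheme from all pairs of vectors, one from each scheme, that have equal secrets. The share lengths add, and the new space $I(X)$ is the intersection of the two old ones. This gives (ii), and (iii) follows from (i) and (ii).
\end{proof}

Our schemes all come from the next result. For integers $k,R \ge 0$ and a set $X \subseteq E$ with $|X| \le k$, let
\[
B_{k,R}(X) = \{Z \subseteq E \colon |Z \sd X| \le R + k - |X|\},
\]
and let $B_{k,R}(X) = \varnothing$ when $|X| > k$.

\begin{theorem}\label{balls}
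Let $k,R \ge 0$ be integers, let $\cA,\cN \subseteq 2^E$, and let $S$ be the union of the families $B_{k,R}(X)$ over all $X \in \cA$. Suppose that $0 < \nu \le \mu$, and that
\begin{itemize}
\item $|B_{k,R}(X)| \le \mu$ for each $X \in \cA$, while
\item $|B_{k,R}(Y) - S| \ge \nu$ for each $Y \in \cN$.
\end{itemize}
Then $\lambda(\cA,\cN) \le 4\mu/\nu$.
\end{theorem}
\begin{proof}
Write $B(X)$ for $B_{k,R}(X)$. Let $0 < u < q$ be integers, and set
\[
\theta = u/q, \qquad p = (1-\theta)^\mu, \qquad s = \left\lceil p(1-p)\tfrac{\nu}{\mu}|\Omega_q| \right\rceil.
\]
Choose $\bF$ with more than $2^n\max(s,|\Omega_q|)$ elements, and let $V = V(q)$, with the maps $T_e$ defined by~\eqref{shift}.

Say that a set $Z \subseteq E$ is \emph{lit} in $\omega \in \Omega_q$ if $\omega(Z) \in \{0,\dotsc,u-1\}$. When $\omega$ is uniformly random, the sets are lit independently, each with probability $\theta$. Let $V_\ell$ be spanned by those $b_\omega$ for which some set of size at most $R+\ell$ is lit in $\omega$. Replacing $Z$ by $Z \sd \{e\}$ changes its size by one, so this sequence is admissible. Let $\Omega(X)$ be the set of $\omega$ in which some member of $B(X)$ is lit. Then
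\begin{equation}\label{translate}
T_XV_{k-|X|} = \langle\Omega(X)\rangle \qquad\text{whenever } |X| \le k,
\end{equation}
and $\Omega(X) = \varnothing$ whenever $|X| > k$.

\begin{claim}\label{subspace}
There is a subspace $U$ of $V$ such that $U \cap \langle\Omega(X)\rangle = \{0\}$ for each $X \in \cA$, and $\dim (U \cap \langle\Omega(Y)\rangle) \ge s$ for each $Y \in \cN$.
\end{claim}
\begin{proof}[Proof of claim:]
Partition $\Omega_q$ into \emph{blocks}, where two functions lie in the same block if they agree outside $S$. Every block has size $L = q^{|S|}$. For each block $O$, identify its members with distinct elements of $\bF$, and let $U_O \subseteq \langle O\rangle$ consist of the vectors of values of the polynomials over $\bF$ of degree less than $\lceil pL \rceil$. Then $\dim U_O = \lceil pL\rceil$, and a nonzero vector of $U_O$ vanishes at fewer than $pL$ members of $O$. Let $U$ be the direct sum of the $U_O$.

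Let $X \in \cA$. Since $B(X) \subseteq S$, the proportion of each block that lies outside $\Omega(X)$ is exactly $(1-\theta)^{|B(X)|}$, which is at least $p$. A vector in $U \cap \langle\Omega(X)\rangle$ thus has at least $pL$ zeros in each block, and so is zero.

Let $Y \in \cN$. If a member of $B(Y)-S$ is lit in $\omega$, then the whole block $O$ containing $\omega$ lies in $\Omega(Y)$, and so $U_O \subseteq \langle\Omega(Y)\rangle$. The proportion of blocks for which this happens is at least
\[
1-(1-\theta)^{\nu} = 1-p^{\nu/\mu} \ge \tfrac{\nu}{\mu}(1-p),
\]
where we use the concavity of $x \mapsto 1-p^x$. Each of these blocks contributes at least $pL$ to the dimension of $U \cap \langle\Omega(Y)\rangle$. This dimension is therefore at least $p(1-p)\tfrac{\nu}{\mu}|\Omega_q|$, and it is an integer.
\end{proof}

A uniformly random linear map $\varphi \colon V \to \bF^s$ fails to be surjective on a given subspace of dimension at least $s$ with probability at most $s/|\bF|$. As $|\bF| > 2^ns$, we can fix $\varphi$ so that it maps $U \cap \langle\Omega(Y)\rangle$ onto $\bF^s$ for every $Y \in \cN$. Consider the scheme
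\[
\cC = \big\{\big(\varphi(P(0)),P(a_1),\dotsc,P(a_n)\big) \colon P \in \cP_k,\ P(0) \in U\big\}.
\]
By Lemma~\ref{division} and~\eqref{translate}, the constant terms of the polynomials in $\cP_k$ that vanish at $a_e$ for all $e \in X$ form exactly the space $\langle\Omega(X)\rangle$. Hence
\[
I(X) = \varphi\big(U \cap \langle\Omega(X)\rangle\big) \qquad\text{for all } X \subseteq E.
\]
By Claim~\ref{subspace} and the choice of $\varphi$, the sets in $\cA$ are qualified and the sets in $\cN$ are blind. Each share lies in $V$, so the ratio is
\[
\frac{|\Omega_q|}{s} \le \frac{\mu}{p(1-p)\nu}.
\]
The theorem follows, since $u$ and $q$ can be chosen to make $p$ arbitrarily close to $\tfrac12$.
\end{proof}

Taking $R = 0$ gives the following corollary, which contains Theorem~\ref{slices}.

\begin{corollary}\label{onelayer}
If $\cA$ and $\cN$ are disjoint families such that $|Y| \le r \le |X|$ for all $X \in \cA$ and $Y \in \cN$, then $\lambda(\cA,\cN) \le 4$.
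\end{corollary}
\begin{proof}
For $X \in \cA$, the family $B_{r,0}(X)$ is either $\{X\}$ or empty, so $S \subseteq \cA$. Each $Y \in \cN$ therefore belongs to $B_{r,0}(Y)-S$. Apply Theorem~\ref{balls} with $\mu = \nu = 1$.
\end{proof}

To handle several layers at constant cost, we take $R$ to be linear in $n$. Call a family of subsets of $E$ \emph{thin} if no ball of radius $n/25$ contains more than six of its members.

\begin{lemma}\label{thin}
Let $n$ be sufficiently large, let $1 \le j \le n$, and let $G \subseteq \binom{E}{j}$ be thin. If $\cN$ is the family of all sets of size at most $j+2$ that contain no member of $G$, then $\lambda(G,\cN) \le 19700$.
\end{lemma}
\begin{proof}
Every set of size $j-1$ is in $\cN$, and subsets of blind sets are blind, so we may discard from $\cN$ the sets of size less than $j-1$. Let $k = j+2$ and $R = \lfloor n/50\rfloor - 3$, write $B(X)$ for $B_{k,R}(X)$, and let $S = \bigcup_{X \in G}B(X)$.

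For $X \in G$, the ball $B(X)$ has radius $R+2$, so its size is
\[
\mu = \sum_{i \le R+2}\binom{n}{i} = (1+o(1))\,49^2\Big(1+\frac{1}{49}+\frac{1}{49^2}+\dotsb\Big)\binom{n}{R} \le 2460\binom{n}{R}.
\]

\begin{claim}\label{escape}
$|B(Y)-S| \ge \tfrac12\binom{n}{R}$ for each $Y \in \cN$.
\end{claim}
\begin{proof}[Proof of claim:]
The radius of $B(Y)$ is $h = R+j+2-|Y|$, and $R \le h \le R+3 \le n/50$. Let $D$ be a uniformly random $h$-subset of $E$, and let $Z = Y \sd D$, so that $Z \in B(Y)$. As $\binom{n}{h} \ge \binom{n}{R}$, it is enough to show that $Z \in S$ with probability at most $\tfrac12$.

Fix $X \in G$, and let $m = |X-Y|$. Since $Y$ does not contain $X$, we have $m \ge 1$, and so
\[
|X \sd Y| = 2m + |Y| - j \le 2m+2 \le 4m.
\]
Moreover,
\begin{align*}
|Z \sd X| &= h + |X \sd Y| - 2|D \cap (X \sd Y)| \\
&= R + 2 + 2m - 2|D \cap (X \sd Y)|.
\end{align*}
Thus $Z \in B(X)$ if and only if $|D \cap (X \sd Y)| \ge m$. The expected size of $D \cap (X \sd Y)$ is at most $4mh/n \le 0.08m$, so Markov's inequality shows that $Z \in B(X)$ with probability at most $0.08$.

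If $B(X)$ meets $B(Y)$, then $|X \sd Y| \le 2R+5 \le n/25$. Since $G$ is thin, this holds for at most six sets $X \in G$. Therefore $Z \in S$ with probability at most $0.48$.
\end{proof}

Theorem~\ref{balls}, with $\nu = \tfrac12\binom{n}{R}$, now gives $\lambda(G,\cN) \le 8 \cdot 2460 < 19700$.
\end{proof}

\section{Counting access structures}

In this section it is convenient to count all \emph{up-sets}, meaning all families of subsets of $E$ that are closed under taking supersets; only two of these are not access structures. Let $\psi(n)$ be their number, which is also the number of antichains in $2^E$. Note that $\psi(n) \ge 2^N$, where $N = \binom{n}{\lfloor n/2\rfloor}$.

Call a family of sets of the same size \emph{scattered} if every component of the subgraph that it induces in the Johnson graph has at most two vertices. An antichain has \emph{type $r$} if all its members have size $r-1$, $r$ or $r+1$, its members of size $r-1$ form a scattered family, and so do its members of size $r+1$. We use the following structure theorem, which underlies Korshunov's asymptotic solution of Dedekind's problem~\cite{Korshunov81}; see also~\cite{Korshunov03}, and~\cite{JMP} for a recent treatment. Korshunov's work is also the basis of the bound in~\cite{BeimelFarras}.

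\begin{theorem}[Korshunov]\label{korshunov}
All but $o(\psi(n))$ of the antichains in $2^{[n]}$ have type $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$.
\end{theorem}

For an up-set $\Gamma$ and an integer $r$, let
\[
G^-_r(\Gamma) = \Gamma \cap \tbinom{E}{r-1} \qquad\text{and}\qquad G^+_r(\Gamma) = \tbinom{E}{r+1} - \Gamma.
\]
We say that $\Gamma$ is \emph{centred at $r$} if it contains no set of size at most $r-2$, it contains every set of size at least $r+2$, and both $G^-_r(\Gamma)$ and $G^+_r(\Gamma)$ are scattered.

\begin{lemma}\label{typical}
For all but $o(\psi(n))$ up-sets $\Gamma$ on $[n]$, there is some $r \in \{\lfloor n/2\rfloor,\lceil n/2\rceil\}$ such that $\Gamma$ is centred at $r$, and both $G^-_r(\Gamma)$ and $G^+_r(\Gamma)$ are thin.
\end{lemma}
\begin{proof}
We first restate Theorem~\ref{korshunov} in terms of up-sets.

\begin{claim}\label{centred}
All but $o(\psi(n))$ up-sets are centred at $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$.
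\end{claim}
\begin{proof}[Proof of claim:]
Fix $r$. Associate with $\Gamma$ the antichain consisting of its minimal members of size at most $r$ and its maximal nonmembers of size more than $r$. This is a bijection from up-sets to antichains. Indeed, its inverse sends an antichain $A$ to the family consisting of the sets of size at most $r$ that contain a member of $A$, and the sets of size more than $r$ that are contained in no member of $A$. An up-set is centred at $r$ exactly when the associated antichain has type $r$, so the claim follows from Theorem~\ref{korshunov} when $n$ is even.

When $n = 2r+1$, it remains to check that only $o(\psi(n))$ up-sets are centred at both $r$ and $r+1$. Such an up-set is determined by the two scattered families $G^-_{r+1}(\Gamma)$ and $G^+_r(\Gamma)$. A scattered family is a union of two stable sets of the Johnson graph, so each of these families has $O(N/n)$ members. Hence there are only $2^{o(N)}$ such up-sets.
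\end{proof}

\begin{claim}\label{switch}
Let $r \in \{\lfloor n/2\rfloor,\lceil n/2\rceil\}$. Only $o(\psi(n))$ up-sets $\Gamma$ are centred at $r$ while $G^-_r(\Gamma)$ is not thin.
\end{claim}
\begin{proof}[Proof of claim:]
For such an up-set, some ball of radius $n/25$ contains seven members of $G^-_r(\Gamma)$, and so meets four distinct components $C_1,\dotsc,C_4$ of the graph that $G^-_r(\Gamma)$ induces. The binary entropy of $1/25$ is less than $0.243$, so the ball has at most $2^{0.243n}$ members. Each $C_i$ consists of a member of the ball and at most one of its neighbours in $J(n,r-1)$. Thus, over all $\Gamma$, there are at most $2^n(n^22^{0.243n})^4$ possibilities for $(C_1,\dotsc,C_4)$.

Fix one of them. Let $C = C_1 \cup \dotsb \cup C_4$, and let $\partial C$ be the family of $r$-sets that contain a member of $C$. Two distinct $(r-1)$-subsets of an $r$-set are adjacent, so no $r$-set contains members of two different components. Each $(r-1)$-set lies in $n-r+1 \ge n/2$ sets of size $r$, and therefore $|\partial C| \ge 2n$.

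Let $\Gamma$ be centred at $r$, with each $C_i$ a component of $G^-_r(\Gamma)$. Every member of $\Gamma$ that is properly contained in a set in $C \cup \partial C$ belongs to $C$. Hence $\Gamma-(C \cup \mathcal D)$ is an up-set for every $\mathcal D \subseteq \partial C$. Both $\Gamma$ and $\mathcal D$ can be recovered from this up-set, so there are at most $2^{-2n}\psi(n)$ choices for $\Gamma$. The number of up-sets in the claim is therefore at most
\[
2^n(n^22^{0.243n})^4\, 2^{-2n}\psi(n) = n^82^{-0.028n}\psi(n) = o(\psi(n)). \qedhere
\]
\end{proof}

The map $\Gamma \mapsto \Gamma^* = \{X \colon E-X \notin \Gamma\}$ is a bijection on up-sets. If $\Gamma$ is centred at $r$, then $\Gamma^*$ is centred at $n-r$, and $G^-_{n-r}(\Gamma^*) = \overline{G^+_r(\Gamma)}$. Complementation preserves distances, so Claim~\ref{switch} also holds with $G^+_r$ in place of $G^-_r$. The lemma now follows from Claim~\ref{centred}.
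\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $n$ be large, and let $\Gamma$ and $r$ satisfy the conclusion of Lemma~\ref{typical}. Write $G^- = G^-_r(\Gamma)$ and $G^+ = G^+_r(\Gamma)$. Let $\cA$ be the family of members of $\Gamma$ of size at least $r$, and let $\cN$ be the family of nonmembers of size at most $r$. Then $\Gamma = G^- \cup \cA$ and $2^E-\Gamma = \cN \cup G^+$, so Lemma~\ref{operations} gives
\[
\sigma(\Gamma) \le \lambda(G^-,\cN \cup G^+) + \lambda(\cA,\cN) + \lambda(\overline{G^+},\overline{\cA}).
\]

The sets in $\cN \cup G^+$ have size at most $r+1$ and contain no member of the thin family $G^-$. By Lemma~\ref{thin} with $j = r-1$, the first term is at most $19700$. The second term is at most $4$ by Corollary~\ref{onelayer}.

The family $\overline{G^+}$ is thin, and its members have size $n-r-1$. The sets in $\overline{\cA}$ have size at most $n-r$, and none of them contains a member of $\overline{G^+}$, because no set in $\cA$ is contained in a set in $G^+$. So the third term is also at most $19700$ by Lemma~\ref{thin}. Therefore $\sigma(\Gamma) \le 39404$.
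\end{proof}

We have made no attempt to optimize the constant. Nearly all of it comes from the two outer layers, and we do not know whether it can be brought down to $4+o(1)$.

Long secrets cannot be avoided by linear schemes. After padding the shares, a linear scheme with ratio at most $c$ and a secret of at most $s$ bits is a subspace of a binary space of dimension at most $(cn+1)s$. Such schemes therefore realize at most $s2^{(cn+1)^2s^2}$ access structures. Since $\psi(n) \ge 2^N$, almost all access structures require $s \ge 2^{n/2-o(n)}$ when $c$ is constant. It would be interesting to know whether singly exponential secrets are enough.

We finish by noting that Theorem~\ref{balls} gives a polynomial bound for \emph{every} access structure that is confined to a bounded number of layers, with no assumption of thinness.

\begin{corollary}
Let $j,w \ge 0$ be integers, and let $\Gamma$ be an access structure on $[n]$ whose members have size at least $j$ and whose nonmembers have size at most $j+w$. Then $\sigma(\Gamma) \le 4(w+1)\sum_{i \le w}\binom{n}{i}$.
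\end{corollary}
\begin{proof}
Let $\cN_j$ be the family of nonmembers of size at most $j$, and for $j < k \le j+w$ let $\cN_k$ be the family of nonmembers of size exactly $k$. By Lemma~\ref{operations}(iii), it suffices to show that $\lambda(\Gamma,\cN_k) \le 4\sum_{i \le w}\binom{n}{i}$ for each $k$. For $k = j$, this follows from Corollary~\ref{onelayer}.

Let $k > j$. If $|Y| = k$ and $Y \in B_{k,0}(X)$, then $|X \sd Y| \le |Y|-|X|$, so $X \subseteq Y$. Hence no $Y \in \cN_k$ lies in $B_{k,0}(X)$ for any $X \in \Gamma$, while $Y \in B_{k,0}(Y)$. For $X \in \Gamma$, the family $B_{k,0}(X)$ is empty or is a ball of radius at most $w$. So Theorem~\ref{balls} applies with $\nu = 1$ and $\mu = \sum_{i \le w}\binom{n}{i}$.
\end{proof}

\end{document}
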